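# Modular functoriality for automorphic forms over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group over a global function field, let a group $\Sigma$ of prime order $\ell$ different from the characteristic act on $G$, and put $H=(G^\Sigma)^\circ$. We construct an $L$-homomorphism ${}^LH\to{}^LG$ in characteristic $\ell$ and prove that it preserves automorphy of V. Lafforgue's parameters, with control of the level. There is no further condition on $\ell$, on $G$, or on the action. This was previously known for cyclic base change with $\ell$ odd and good.

## 1. Introduction

### 1.1. Setting

Let $X/\mathbf F_q$ be a smooth projective geometrically connected curve of characteristic $p$. Let $F$ be its function field, $\mathbf A$ the adeles, $\Gamma$ the absolute Galois group, and $\mathrm{Weil}_F$ the Weil group. Fix a prime $\ell\ne p$, and put $\Lambda=\mathbf F_\ell$ and $k=\overline{\mathbf F}_\ell$. (The letters $p$ and $\ell$ are interchanged in [F1].)

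For a connected reductive group $G/F$, let $\mathcal X_G$ be the set of isomorphism classes of pairs $(Q,y)$, where $Q$ is a $G$-torsor over $F$ and $y\in Q(\mathbf A)$. Thus
$$\mathcal X_G=\coprod_{\alpha\in\ker^1(F,G)}G_\alpha(F)\backslash G(\mathbf A).$$
Put $\mathcal A_G=C_c^\infty(\mathcal X_G,\Lambda)$. By work of V. Lafforgue and C. Xue, the commutative *excursion algebra* $\mathrm{Exc}(G)$ acts on $\mathcal A_G$ and commutes with $G(\mathbf A)$.

A parameter $\rho:\mathrm{Weil}_F\to{}^LG(k)$ defines a character $\chi_\rho:\mathrm{Exc}(G)\to k$, which records exactly the $\widehat G(k)$-conjugacy class of its semisimplification. For a compact open $K\subset G(\mathbf A)$, call $\rho$ *automorphic of level $K$* if $\ker\chi_\rho$ lies in the support of the module $\mathcal A_G^K$. Call it *automorphic* if this holds for some $K$. After the flat extension of scalars $\Lambda\to k$, this is the definition in [F1, §5.2].

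### 1.2. Previous results

Treumann and Venkatesh [TV] discovered that mod $\ell$ Hecke eigenvalues transfer to $G$ from the fixed group of an automorphism of order $\ell$. They work over number fields, with unramified Hecke operators. For general groups, these eigenvalues do not determine the parameter.

Over function fields, Feng [F1, Theorem 1.6] proved the transfer of the full parameter for cyclic base change of degree $\ell$, when $\ell$ is odd and good for $\widehat G$. Characteristic zero consequences, for large $\ell$ and parameters with large image, are in [BFHKT].

The local theorems of [F1] have since been superseded. The 2026 revision of [F2] proves local modular functoriality for the Fargues–Scholze correspondence, for general automorphisms of order $\ell$ and all $\ell\neq p$. Finiteness of the relevant Tate cohomology is proved in [DN]. The global problem is left open in the introduction of [F2]: "We still do not know how to generalize the *global* arguments even in the function field case." We solve it here for function fields.

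### 1.3. New results

Let $\Sigma=\langle\sigma\rangle$ have order $\ell$ and act on $G$ over $F$. Put $H=(G^\Sigma)^\circ$. Then $\Sigma$ acts on $\mathcal A_G$ and on $\mathrm{Exc}(G)$. Write $\mathrm{Nm}(a)=\prod_{j=0}^{\ell-1}\sigma^j(a)$.

**Theorem A.** There is an $L$-homomorphism $\psi:{}^LH\to{}^LG$ such that
$$\big(\mathrm{Nm}(a)f\big)\big|_{\mathcal X_H}=\psi^*(a)\big(f|_{\mathcal X_H}\big)\qquad\text{for all }a\in\mathrm{Exc}(G),\ f\in\mathcal A_G^\Sigma.\tag{1}$$
On maximal tori, $\psi$ is dual to the norm map. At almost all places it induces the normalized Brauer homomorphism of [TV].

Call a compact open $K\subset G(\mathbf A)$ *neat* if its projection to some $G(F_v)$ is pro-$p$.

**Theorem B (global modular functoriality).** If $\rho$ is automorphic for $H$, then $\psi\circ\rho$ is automorphic for $G$. More precisely, let $K$ be neat and $\Sigma$-stable. If $\rho$ has level $K\cap H(\mathbf A)$, then $\psi\circ\rho$ has level $K$.

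The same holds for the action of any finite $\ell$-group, with $\psi$ a composite of homomorphisms from Theorem A.

**Theorem C (base change for every $\ell$).** Let $H_0/F$ be connected reductive. Let $E/F$ be a finite separable extension whose Galois closure has $\ell$-power degree. Then the standard base change homomorphism ${}^LH_0\to{}^L(\mathrm{Res}_{E/F}H_{0,E})$ preserves automorphy.

Theorem C removes the hypotheses "odd" and "good" from [F1, Theorem 1.6]. It includes quadratic base change mod $2$, and the bad primes $3$ and $5$ for exceptional groups. Theorem B also gives a prescribed finite level, whereas the proof in [F1] passes to infinite level at an auxiliary place.

Theorem B includes transfers that do not exist in characteristic zero. For example, take $\ell=2$ and $\mathrm{Sp}_{2a}\times\mathrm{Sp}_{2b}\subset\mathrm{Sp}_{2a+2b}$. We obtain global functoriality along a homomorphism $\mathrm{SO}_{2a+1}\times\mathrm{SO}_{2b+1}\to\mathrm{SO}_{2a+2b+1}$ with finite kernel.

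### 1.4. Method

Sheaf-theoretic Smith theory is due to Treumann [Tr]. The use of norms comes from [TV] and [F1]. The idea of using the Tate construction to obtain a Brauer functor for all $\ell$ comes from [F2]. We need such a functor over powers of a global curve, and construct it directly in §4.

The new global argument is in §5. It does not compute the fixed points of a stack of shtukas, and it uses no localization theorem on that stack. It uses pullback along the proper map from $H$-shtukas to $G$-shtukas, followed by a perverse truncation. The resulting maps need not be isomorphisms, but they intertwine excursion operators, and that suffices.

## 2. Standard material

We write $U$ for a dense open subset of $X$ over which all the data extend. We shrink $U$ whenever convenient, and categories of sheaves are understood in the limit over $U$.

For a nonempty finite set $I$, let $\eta_I$ be the generic point of $U^I$ and $\zeta$ a geometric point over it. Let $s$ be the geometric generic point of the diagonal. Fix a specialization from $\zeta$ to $s$. It gives a map $\mathrm{sp}:\mathcal M_s\to\mathcal M_\zeta$ for every sheaf $\mathcal M$ on $U^I$.

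### 2.1. Fixed groups

Since $\ell\ne p$, the group $G^\Sigma$ is smooth and $H$ is reductive. Over $\overline F$ there is a $\Sigma$-stable Borel pair $(B,T)$, and $(T^\Sigma)^\circ$ is a maximal torus of $H$ ([St1, §§7–8], [DM, Théorème 1.8]). The sum of the positive coroots is a $G$-regular cocharacter of this torus.

Maximal tori of $H$ are conjugate, so we may fix a maximal torus $T_H\subset H_{F^s}$ and a $G$-regular $\lambda\in X_*(T_H)$. From now on $(B,T)$ and $(B_H,T_H)$ denote the Borel pairs of $G$ and $H$ defined by $\lambda$. We have
$$X_*(T)^\Sigma=X_*(T_H),\qquad (B^u)^\Sigma=B_H^u,$$
where $u$ denotes the unipotent radical. The second equality holds because $\lambda$ contracts $(B^u)^\Sigma$ to the identity, so this group is connected. Put $N\mu=\sum_j\sigma^j\mu\in X_*(T_H)$ for $\mu\in X_*(T)$.

The group $\pi_0(G^\Sigma)$ is an $\ell$-group. To see this, take $\Sigma$-cohomology of the isogeny $Z(G)^\circ\times G^{\rm sc}\to G$. The group $(G^{\rm sc})^\Sigma$ is connected [St1, §8], while the component group for a torus and the $H^1$ of the kernel are killed by $\ell$.

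### 2.2. Geometric Satake

Let $\mathrm{Gr}_{G,I}\to U^I$ be the Beilinson–Drinfeld Grassmannian, and $\mathrm{Hk}_{G,I}=[L^+G\backslash\mathrm{Gr}_{G,I}]$. We omit $I$ when it is a singleton. All complexes on these stacks are bounded below, have constructible cohomology, and have *bounded support*, meaning support in a finite type closed subscheme of $\mathrm{Gr}_{G,I}$.

We use the relative perverse $t$-structure of [HS], normalized on $\mathrm{Gr}_{G,I}$. It is tested on geometric fibres, so its truncations $\tau$ commute with base change. They preserve universal local acyclicity (ULA). On ULA perverse sheaves, restriction to the fibre over $\eta_I$ is fully faithful [HS, Theorems 1.1, 1.9, 1.10].

Let $\mathrm{Sat}_{G,I}$ be the abelian category of ULA perverse sheaves on $\mathrm{Hk}_{G,I}$, and put $\omega(A)=H^*(\mathrm{Gr}_{G,I,s},A_s)$. The functor $\omega$ is **exact and faithful**. Indeed, total cohomology is exact and faithful on every geometric fibre, and the direct images of $A$ on $U^I$ are lisse.

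We use geometric Satake in the following form ([MV, §§3, 5, 6, 14], [Zh, §5], [La, §§1, 12, 13], [F1, §2.1]).

**(S1)** There is a tensor equivalence $\mathcal S:\mathrm{Rep}_\Lambda({}^LG)\to\mathrm{Sat}_G$ with fibre functor $\omega$. Here ${}^LG=\widehat G\rtimes\Gamma$, and the splitting is given by the Galois action on $\omega$. Over the point $s$ one gets $\mathrm{Rep}_\Lambda(\widehat G)$; let $\delta$ be its unit object. Over $k$, a square root of $q$ identifies ${}^LG$ with Langlands' $L$-group, compatibly with base change homomorphisms [F1, §§2.1, 2.5].

**(S2)** There is an exact functor $W\mapsto P_W$ from $\mathrm{Rep}_\Lambda(({}^LG)^I)$ to ULA perverse sheaves on the product $\mathrm{Hk}_G^I$, with $P_{\boxtimes V_i}=\boxtimes\,\mathcal S(V_i)$. Order $I$, and let $\widetilde{\mathrm{Gr}}_{G,I}$ classify chains of modifications of the trivial torsor. It has maps
$$\mathrm{Hk}_G^I\xleftarrow{\ r\ }\widetilde{\mathrm{Gr}}_{G,I}\xrightarrow{\ m\ }\mathrm{Gr}_{G,I}.$$
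The map $m$ is ind-proper and $m_*r^*$ preserves ULA complexes. The object $\mathcal S_I(W)=m_*r^*P_W$ lies in $\mathrm{Sat}_{G,I}$. Its restriction to the diagonal is $\mathcal S$ of the diagonal restriction of $W$.

**(S3)** Let $U'\to U$ be a finite étale cover over which the tori split. Over $U'^I$, let $S^G_\nu\subset\mathrm{Gr}_{G,I}$ be the union of the semi-infinite orbits of total weight $\nu\in X_*(T)$. Let $c^G_\nu$ denote restriction to $S^G_\nu$ followed by $!$-pushforward to $U'^I$. Then
$$w^G_\nu=c_\nu^G[\langle2\rho_G,\nu\rangle]$$
is $t$-exact, for the standard $t$-structure on $U'^I$, and $\omega=\bigoplus_\nu(w^G_\nu)_s$. The sheaf $w_\nu^G\mathcal S_I(W)$ is lisse, and its stalk at $s$ is the weight space $W_\nu$. For $W=\boxtimes V_i$, the Künneth isomorphism at the generic points of $U'^I$ extends over $U'^I$. At $s$ it gives the tautological decomposition $W_\nu=\bigoplus_{\sum\nu_i=\nu}\bigotimes_i(V_i)_{\nu_i}$.

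Over $\eta_I$ we have $\mathrm{Hk}_{G,I}=\mathrm{Hk}_G^I$. Let $\mathrm{Fr}_i$ be the Frobenius of the $i$th factor. A *Frobenius structure* on a complex $\mathcal K$ is a family of isomorphisms $\mathrm{Fr}_i^*\mathcal K\cong\mathcal K$ over $\eta_I$. The sheaves $\mathcal S_I(W)$ have Frobenius structures natural in $W$. For external products they come from the canonical isomorphism $\mathrm{Frob}^*\cong\mathrm{id}$ on each factor.

All of this is functorial for automorphisms of $G$. So $\Sigma$ acts on ${}^LG$. A representation $W$ of $({}^LG)^I\rtimes\Sigma$ gives a $\Sigma$-equivariant perverse sheaf $\mathcal S_I(W)$ with an equivariant Frobenius structure. Since perverse sheaves form a stack, this is an object of the $\Sigma$-equivariant derived category.

### 2.3. Shtukas and excursion operators

Choose a parahoric model $\mathcal G$ of $G$ over $X$. Let $D$ be a nonempty effective divisor containing its non-reductive locus, and take $U$ disjoint from $D$. Let $\mathcal G_D$ be the Néron dilatation of the unit section along $D$. Its torsors are $\mathcal G$-torsors with a level $D$ structure [MRR]. Put $K_D=\prod_v\mathcal G_D(\mathcal O_v)$.

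The stack of $\mathcal G_D$-shtukas has maps
$$U^I\xleftarrow{\ \pi\ }\mathrm{Sht}_{G,I}\xrightarrow{\ \epsilon\ }\mathrm{Hk}_{G,I}.$$
Its bounded closed substacks are separated Deligne–Mumford stacks, locally of finite type [AH]. Their stabilizers are $p$-groups. Indeed, an automorphism of order prime to $p$ has eigenbundles of constant rank in a faithful representation, so it is trivial if it is trivial along $D$.

Put $\mathsf C_G(\mathcal K)=\pi_!\epsilon^*\mathcal K$, where $\pi_!$ is the colimit over quasi-compact opens. Then $\mathsf C_G(\delta)=\mathcal A_G^{K_D}$, placed in degree $0$. The partial Frobenius maps of $\mathrm{Sht}_{G,I}$ over $\eta_I$ are universal homeomorphisms covering the $\mathrm{Fr}_i$. Hence a Frobenius structure on $\mathcal K$ induces partial Frobenius isomorphisms on $\mathsf C_G(\mathcal K)|_{\eta_I}$.

Let $\mathrm{FWeil}$ be the group of $\overline{\mathbf F}_q$-automorphisms of $\zeta$ lying over products of powers of the partial Frobenius maps of $U^I$. It surjects onto $\mathrm{Weil}_F^I$ [La, Remarque 8.18].

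**Theorem 2.1 (Lafforgue, Xue).** For all $W$ and $j$, the map $\mathrm{sp}$ is bijective for the sheaf $\mathrm H^j\mathsf C_G(\mathcal S_I(W))$. The action of $\mathrm{FWeil}$ on its stalk at $\zeta$ factors through $\mathrm{Weil}_F^I$.

See [La, §8], [X1, §7], [X2] and [F1, §5.2]. These sources differ in their assumptions on coefficients and on the group, so the Appendix recalls the proof in our setting.

Fix $\gamma\in\mathrm{Weil}_F^I$ and a lift $\tilde\gamma\in\mathrm{FWeil}$. A *system over a vector space $M$* consists of:

- a sheaf $\mathcal M$ on $U^I$ for which $\mathrm{sp}$ is bijective;
- partial Frobenius isomorphisms on $\mathcal M|_{\eta_I}$;
- linear maps $M\to\mathcal M_s\to M$.

These data make $\tilde\gamma$ act on $\mathcal M_\zeta$, where we compose the partial Frobenius isomorphisms in a fixed order. The *operator* of the system is
$$M\to\mathcal M_s\xrightarrow{\ \mathrm{sp}^{-1}\circ\,\tilde\gamma\,\circ\,\mathrm{sp}\ }\mathcal M_s\to M.\tag{2}$$
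A morphism of systems is a pair of maps $\mathcal M\to\mathcal M'$ and $M\to M'$ compatible with the data. The map $M\to M'$ then intertwines the two operators.

The algebra $\mathrm{Exc}(G)$ has generators $e(I,\varphi,\gamma)$ for $\varphi\in\mathcal O(\widehat G\backslash({}^LG)^I/\widehat G)$, with the relations of [F1, §2.2]. The map $\varphi\mapsto e(I,\varphi,\gamma)$ is a ring homomorphism, and the relations show that every element of $\mathrm{Exc}(G)$ is equal to a generator. We have $\chi_\rho(e(I,\varphi,\gamma))=\varphi((\rho(\gamma_i))_i)$. An $L$-homomorphism acts on generators by pulling back $\varphi$.

Every $\varphi$ is a matrix coefficient $g\mapsto\xi(gx)$ of some $W$, with $x\in W$ and $\xi\in W^*$ invariant under the diagonal $\widehat G$. These vectors give maps $\delta\to\mathcal S_I(W)_s\to\delta$. They make $\mathrm H^0\mathsf C_G(\mathcal S_I(W))$ a system over $\mathcal A_G^{K_D}$, and $e(I,\varphi,\gamma)$ acts by its operator (2). That this defines an action of $\mathrm{Exc}(G)$ on $\mathcal A_G$ commuting with $G(\mathbf A)$ is Lafforgue's construction ([La, §§9–10], [F1, §5.2]).

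## 3. Three lemmas on the inclusion of $H$ in $G$

The map $\iota:\mathrm{Gr}_{H,I}\to\mathrm{Gr}_{G,I}$ is an ind-proper monomorphism, hence a closed immersion. We also write $\iota$ for the maps on Hecke stacks.

**Lemma 3.1.** On geometric points,
$$\mathrm{Gr}_{G,I}^\Sigma=\mathrm{Gr}_{H,I},\qquad\widetilde{\mathrm{Gr}}{}_{G,I}^\Sigma=\widetilde{\mathrm{Gr}}_{H,I},\qquad(S_\nu^G)^\Sigma=S_\nu^H\quad(\nu\in X_*(T_H)).$$

*Proof.* A geometric fibre of $\mathrm{Gr}_{G,I}$ is a product of affine Grassmannians over an algebraically closed field $\kappa$. Each factor is the disjoint union of the orbits $B^u(\kappa((z)))\,z^\nu$. An orbit containing a fixed point has $\nu\in X_*(T)^\Sigma$.

The stabilizer of $z^\nu$ in $B^u(\kappa((z)))$ is nilpotent and killed by a power of $p$. Its $H^1(\Sigma,-)$ is therefore trivial, by induction on a central series. So the fixed points of the orbit are $B_H^u(\kappa((z)))\,z^\nu$. This proves the first and third equalities. For the second, apply the first to every term of a chain. ∎

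By the Bruhat–Tits fixed point theorem we may choose $\mathcal G$ to be $\Sigma$-stable. Let $\mathcal H$ be any parahoric model of $H$.

**Lemma 3.2.** For all sufficiently large $D$, and then all sufficiently large $D'$, the inclusion extends to a $\Sigma$-invariant homomorphism $\mathcal H_{D'}\to\mathcal G_D$. The induced map $\mathrm{Sht}_{H,I}\to\mathrm{Sht}_{G,I}$ is representable, and proper on bounded closed substacks.

*Proof.* We use the theorem of Breutmann and Yun ([Br], [Yun]): a closed embedding of a parahoric group scheme over $X$ into a smooth affine group scheme induces a finite map on stacks of iterated shtukas.

Regard $\mathcal O(G)$ as a constant quasi-coherent sheaf on $X$. Let $\mathcal N\subset\mathcal O(G)$ be the preimage of $\mathcal O(\mathcal H)\subset\mathcal O(H)$. It is an $\mathcal H$-module under right translation, hence a union of coherent submodules.

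Choose a coherent submodule $\mathcal V\subset\mathcal N$ whose image generates the algebra $\mathcal O(\mathcal H)$. Enlarge it so that its generic fibre is $G$-stable. Then $\mathcal V$ is a vector bundle. Its matrix coefficients include its image in $\mathcal O(\mathcal H)$, so $\mathcal H\to\mathrm{GL}(\mathcal V)$ is a closed embedding. Generically this embedding factors through $G$.

Dilatation divides the augmentation ideal by a local equation of the divisor. Hence any homomorphism of generic fibres extends after a sufficiently deep dilatation of the source. We obtain $\mathcal H_{D'}\to\mathcal G_D\to\mathrm{GL}(\mathcal V)$. The first map is $\Sigma$-invariant because it is so generically.

On iterated shtukas over $U^I$, the composite is finite: it is a finite étale level map followed by the map of Breutmann and Yun. The second map is separated, so the first is proper. Forgetting the intermediate modifications is proper and surjective on suitable bounded substacks, so properness passes to $\mathrm{Sht}_{H,I}\to\mathrm{Sht}_{G,I}$. This map is injective on stabilizers, hence representable. ∎

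**Lemma 3.3.** Let $K$ be neat and $\Sigma$-stable, and put $K_H=K\cap H(\mathbf A)$. Then $\mathcal X_H/K_H\to\mathcal X_G/K$ is injective. Consequently restriction is a surjection $(\mathcal A_G^K)^\Sigma\to\mathcal A_H^{K_H}$.

*Proof.* Let $K$ have pro-$p$ projection at $v$. Suppose $(Q,y)$ and $(Q',y')$ in $\mathcal X_H$ have the same image. Let $Y$ be the nonempty set of isomorphisms $\phi:Q\times^HG\to Q'\times^HG$ with $\phi(y)\in y'K$.

The set $Y$ is a torsor under the group of $F$-automorphisms of $Q\times^HG$ preserving $yK$. This group is discrete and compact, and it embeds in the projection of $K$ at $v$. So it is a finite $p$-group. Hence $\Sigma$ has a fixed point $\phi\in Y$.

Write $\phi(y)=y'g$. Then $g\in K^\Sigma$. Since $\pi_0(G^\Sigma)$ is an $\ell$-group, $g_v\in H(F_v)$. The map $\phi$ carries the connected component $Q$ of $Q\times^HG^\Sigma$ to a connected component of $Q'\times^HG^\Sigma$. That component contains $y'_vg_v$, so it is $Q'$. Thus $\phi$ is an isomorphism of $H$-torsors and $g\in K_H$. This proves injectivity.

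For surjectivity, extend functions by zero. ∎

## 4. The Brauer functor

### 4.1. Stable perverse cohomology

Consider a stack with trivial $\Sigma$-action. For a bounded complex $\mathcal K$ of $\Lambda[\Sigma]$-modules on it, put $\mathcal K^{h\Sigma}=R\mathcal Hom_{\Lambda[\Sigma]}(\Lambda,\mathcal K)$.

In any bounded range of degrees, this is computed by a finite piece of the periodic free resolution of $\Lambda$. So in that range it agrees with a finite iterated extension of shifts of $\mathcal K$. In particular, $(-)^{h\Sigma}$ commutes with pullback and with $!$-pushforward.

Let $\theta\in H^2(\Sigma,\Lambda)$ be the class of $0\to\Lambda\to\Lambda[\Sigma]\to\Lambda[\Sigma]\to\Lambda\to0$. The cone of $\theta:\mathcal K^{h\Sigma}\to\mathcal K^{h\Sigma}[2]$ is built from two shifts of $\mathcal K$, so it is bounded. For $\mathcal K$ on $\mathrm{Hk}_{H,I}$ and $j\in\mathbf Z/2$, we can therefore define
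$$\mathsf T^j(\mathcal K)={}^p\mathrm H^n(\mathcal K^{h\Sigma}),\qquad n\gg0,\quad n\equiv j\pmod 2,$$
identifying different $n$ by $\theta$. On a point, the same construction gives Tate cohomology $\widehat H^j(\Sigma,-)$.

Call $\mathcal K\to\mathcal K'$ a *Tate equivalence* if the cone of $\mathcal K^{h\Sigma}\to\mathcal K'^{h\Sigma}$ is bounded. Such a map induces isomorphisms on $\mathsf T^j$.

**Lemma 4.1 (Smith localization).** Let $g:Y\to Z$ be a separated map of schemes of finite type over a field of characteristic $p$, with $\Sigma$ acting on $Y$ over $Z$. Let $\mathcal K$ be a bounded constructible equivariant complex on $Y$. Then $g_!\mathcal K\to g_!(\mathcal K|_{Y^\Sigma})$ is a Tate equivalence.

*Proof.* Its fibre is the $!$-pushforward from $Y^\circ=Y\smallsetminus Y^\Sigma$, on which $\Sigma$ acts freely. Applying $(-)^{h\Sigma}$ gives the $!$-pushforward of the descended complex on the algebraic space $Y^\circ/\Sigma$. This is bounded. ∎

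For $\nu\in X_*(T_H)$ put $d(\nu)=\langle2\rho_G-2\rho_H,\nu\rangle$. The parity of the dimension of an $L^+G$-orbit is locally constant on $\mathrm{Gr}_{G,I}$, and likewise for $H$. So $\mathrm{Hk}_{H,I}=\mathrm{Hk}^+\sqcup\mathrm{Hk}^-$, according as these two parities agree or differ. The locus $S_\nu^H$ lies over $\mathrm{Hk}^+$ exactly when $d(\nu)$ is even.

For a $\Sigma$-equivariant perverse sheaf $A$ on $\mathrm{Hk}_{G,I}$, define
$$\Phi(A)=\mathsf T^0(\iota^*A)\ \text{ on }\mathrm{Hk}^+,\qquad\Phi(A)=\mathsf T^1(\iota^*A)\ \text{ on }\mathrm{Hk}^-.$$
The construction commutes with base change, in particular to the diagonal and to $s$. An equivariant Frobenius structure on $A$ induces a Frobenius structure on $\Phi(A)$.

**Lemma 4.2.** There are natural isomorphisms, compatible with base change,
$$w_\nu^H\,\mathsf T^j(\iota^*A)\cong\widehat H^{\,j-d(\nu)}(\Sigma,w_\nu^GA)\qquad(\nu\in X_*(T_H)).\tag{3}$$
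They give a natural isomorphism $\alpha:\omega(\Phi A)\cong\widehat H^0(\Sigma,\omega A)$.

*Proof.* Put $b=\langle2\rho_H,\nu\rangle$. For $n\gg0$,
$$w_\nu^H\,{}^p\mathrm H^n\big((\iota^*A)^{h\Sigma}\big)=\mathrm H^{n+b}\big((c_\nu^H\iota^*A)^{h\Sigma}\big)\cong\mathrm H^{n+b}\big((c_\nu^GA)^{h\Sigma}\big)=H^{n-d(\nu)}(\Sigma,w_\nu^GA).$$
The outer equalities use the $t$-exactness in (S3). The middle isomorphism is given by Lemmas 3.1 and 4.1.

Now sum over $\nu$. The weights of $T$ not fixed by $\Sigma$ contribute a free $\Lambda[\Sigma]$-module to $\omega A$, and this has no Tate cohomology. ∎

**Lemma 4.3.** If $W$ is a representation of $({}^LG)^I\rtimes\Sigma$, then $\mathsf T^j(\iota^*\mathcal S_I(W))$ belongs to $\mathrm{Sat}_{H,I}$.

*Proof.* We must prove the ULA property. We first show that $\iota^*P_W$ is ULA on $\mathrm{Hk}_H^I$; this does not involve the action of $\Sigma$.

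If $W=\boxtimes V_i$, then $\iota^*P_W=\boxtimes\,\iota^*\mathcal S(V_i)$. Each factor is ULA after shrinking $U$, by Deligne's generic local acyclicity theorem. In general, $W$ has a finite filtration with simple quotients. Since $\Lambda$ is perfect, each of these is a direct summand of an external product. The claim follows.

Next apply Lemma 4.1 to $m^{-1}(\mathrm{Gr}_{H,I})\to\mathrm{Gr}_{H,I}$. By Lemma 3.1 we get a Tate equivalence
$$\iota^*\mathcal S_I(W)\longrightarrow\mathcal K':=m_{H*}\,r_H^*\,\iota^*P_W.$$
The complex $\mathcal K'$ is ULA. In any bounded range of degrees, $\mathcal K'^{h\Sigma}$ agrees with a finite extension of shifts of $\mathcal K'$. Its perverse cohomology sheaves are therefore ULA by [HS, Theorem 1.9]. ∎

For a representation $V$ of ${}^LG\rtimes\Sigma$, let $\Phi V$ be the representation of ${}^LH$ corresponding to $\Phi(\mathcal S V)$. By Lemma 4.2 its underlying space is $\widehat H^0(\Sigma,V)$.

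**Lemma 4.4.** For representations $V_i$ of ${}^LG\rtimes\Sigma$ there is a natural map in $\mathrm{Sat}_{H,I}$,
$$\mathcal S_I(\boxtimes\,\Phi V_i)\longrightarrow\Phi\big(\mathcal S_I(\boxtimes V_i)\big),$$
which respects Frobenius structures. Under $\omega$ and $\alpha$ it is the cup product $\bigotimes\widehat H^0(\Sigma,V_i)\to\widehat H^0(\Sigma,\bigotimes V_i)$.

*Proof.* Put $\mathcal K_i=\iota^*\mathcal S(V_i)$. Over $\eta_I$, the cup product $\boxtimes\,\mathcal K_i^{h\Sigma}\to(\boxtimes\mathcal K_i)^{h\Sigma}$ and the $t$-exactness of $\boxtimes$ give maps
$$\boxtimes_i\,{}^p\mathrm H^{n_i}(\mathcal K_i^{h\Sigma})\longrightarrow{}^p\mathrm H^{\sum n_i}\big((\boxtimes\mathcal K_i)^{h\Sigma}\big).$$
They commute with $\theta$, so they define a map of the required form over $\eta_I$. This map respects Frobenius structures. Indeed, cup products are natural and commute with pullback, and the canonical isomorphism $\mathrm{Frob}^*\cong\mathrm{id}$ commutes with $\iota^*$, with $(-)^{h\Sigma}$ and with truncation.

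The isomorphism (3) is built from restriction to a closed subscheme, $!$-pushforward and shifts. The first two commute with Künneth maps and cup products. Moving a shift past $\boxtimes$ introduces a sign that depends only on the parities of the degrees involved.

Hence, on the summand of weights $(\nu_i)$, our map becomes under (3) the cup product on $\widehat H^0$, times a sign. That sign depends only on the parities of the numbers $\langle2\rho_G,\nu_i\rangle$ and $\langle2\rho_H,\nu_i\rangle$. These parities are locally constant on $\mathrm{Hk}_H^I$. Multiply our map by the resulting locally constant sign.

By Lemma 4.3 and full faithfulness, the corrected map extends uniquely from $\eta_I$ to $U^I$. After applying $w_\nu^H$, it is a map of lisse sheaves on $U'^I$ which agrees with the cup product at the generic points. So it agrees with the cup product at $s$, by (S3). ∎

### 4.2. Construction of $\psi$

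For a representation $W$ of $({}^LG)^I$, let $\mathrm{Nm}\,W=\bigotimes_j{}^{\sigma^j}W$ be its tensor induction to $({}^LG)^I\rtimes\Sigma$. As a $\Sigma$-module it is $W^{\otimes\ell}$ with the cyclic action.

A basis of $W$ shows that $W^{\otimes\ell}$ is the sum of a trivial module and a free module. It also shows that
$$W\longrightarrow\widehat H^0(\Sigma,W^{\otimes\ell}),\qquad w\mapsto w^{\otimes\ell},\tag{4}$$
is an isomorphism. This map is linear because $\Lambda=\mathbf F_\ell$, and it is compatible with tensor products.

Put $\Psi_I(W)=\Phi(\mathcal S_I(\mathrm{Nm}\,W))$. Together, $\alpha$ and (4) give a natural identification $\omega\Psi_I(W)=W$. Since $\omega$ is exact and faithful, $\Psi_I$ is additive and exact.

**Proposition 4.5.** There is a homomorphism $\psi:{}^LH\to{}^LG$ over $\Gamma$ with the following properties.

1. Its restriction to $\widehat T_H$ is the map $\widehat T_H\to\widehat T$ dual to $N$.
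2. There are natural isomorphisms $\beta:\mathcal S_I(\psi^*W)\cong\Psi_I(W)$ which respect Frobenius structures and induce the identity of $W$ under $\omega$.
3. For both values of $j$, we have $\mathsf T^j(\iota^*\mathcal S_I(\mathrm{Nm}\,W))\cong\mathcal S_I(\psi^*W)$.

*Proof.* For a singleton $I$, the functor $\Psi$ puts a natural ${}^LH$-action on the underlying space of each representation $V$ of ${}^LG$.

Apply Lemma 4.4 to $\mathrm{Nm}\,V$ and $\mathrm{Nm}\,V'$, and restrict to the diagonal. This shows that the action on $V\otimes V'$ is the tensor product of the actions on $V$ and $V'$.

If $V$ is inflated from $\Gamma$, then $\mathcal S(V)$ is a local system on the unit section, and (4) is $\Gamma$-equivariant. So ${}^LH$ acts on such a $V$ through the given action of $\Gamma$.

Tannaka duality now gives $\psi$ over $\Gamma$, with $\Psi(V)=\mathcal S(\psi^*V)$. If $v$ has weight $\mu$, then $v^{\otimes\ell}$ has weight $N\mu$. This proves property 1.

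For $W=\boxtimes V_i$, Lemma 4.4 supplies $\beta$. It induces the identity under $\omega$, so it is an isomorphism.

A general $W$ has a presentation $W_1\to W_0\to W\to0$ by external products, because its dual embeds in a sum of copies of the regular representation. The maps $\beta$ for $W_1$ and $W_0$ commute with $W_1\to W_0$, since they do so after applying the faithful functor $\omega$. Taking cokernels defines $\beta$ for $W$. It respects Frobenius structures and induces the identity under $\omega$. The latter condition makes it unique and natural. This proves property 2.

Finally, let $u$ generate $H^1(\Sigma,\Lambda)$. On each of $\mathrm{Hk}^\pm$, multiplication by $u$ maps $\Psi_I(W)$ to the $\mathsf T^j$ of the other parity. By (3), under $\omega$ this is
$$u:\widehat H^0(\Sigma,W^{\otimes\ell})\to\widehat H^1(\Sigma,W^{\otimes\ell}),$$
up to signs on weight spaces. This map is bijective, because $W^{\otimes\ell}$ is trivial plus free. Both sheaves lie in $\mathrm{Sat}_{H,I}$ by Lemma 4.3, so property 3 follows. ∎

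## 5. Proof of Theorem A

### 5.1. The identity (1)

Let $f\in\mathcal A_G^\Sigma$. Choose $D$ and $D'$ as in Lemma 3.2, with $f$ invariant under $K_D$. Put $M_G=\mathcal A_G^{K_D}$ and $M_H=\mathcal A_H^{K_{D'}}$.

Represent $a\in\mathrm{Exc}(G)$ by data $(I,W,x,\xi,\gamma)$. Comparing matrix coefficients, we see that

- $\mathrm{Nm}(a)$ is represented by $(I,\mathrm{Nm}\,W,x^{\otimes\ell},\xi^{\otimes\ell},\gamma)$;
- $\psi^*(a)$ is represented by $(I,\psi^*W,x,\xi,\gamma)$.

Put $A=\mathcal S_I(\mathrm{Nm}\,W)$. The vectors $x^{\otimes\ell}$ and $\xi^{\otimes\ell}$ give $\Sigma$-equivariant maps $\delta\to A_s\to\delta$.

Let $\mathcal K$ be the summand of $\iota^*A$ supported on $\mathrm{Hk}^+$. The unit section lies in $\mathrm{Hk}^+$, so we get maps $\delta\to\mathcal K_s\to\delta$. Choose an even $n>0$ such that ${}^p\mathrm H^j(\mathcal K^{h\Sigma})=\mathsf T^j(\mathcal K)$ for all $j\ge n$, and put
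$$\mathcal L=\tau^{\ge n}(\mathcal K^{h\Sigma}).$$
The complex $\mathcal L$ inherits a Frobenius structure, and maps $\tau^{\ge n}(\delta^{h\Sigma})\to\mathcal L_s\to\tau^{\ge n}(\delta^{h\Sigma})$. We compare three systems.

**The first system.** Let $\mathcal M_1=\mathrm H^n(\mathsf C_G(A)^{h\Sigma})$, over the space $H^n(\Sigma,M_G)=\widehat H^0(\Sigma,M_G)$.

By Theorem 2.1, $\mathrm{sp}:\mathsf C_G(A)_s\to\mathsf C_G(A)_\zeta$ is an isomorphism in the derived category of $\Lambda[\Sigma]$-modules. So $\mathcal M_1$ is a system. Its operator is obtained by applying $H^n(\Sigma,-)$ to the composite
$$M_G\to\mathsf C_G(A)_s\xrightarrow{\ \mathrm{sp}^{-1}\circ\,\tilde\gamma\,\circ\,\mathrm{sp}\ }\mathsf C_G(A)_s\to M_G$$
in that category. Since $M_G$ lies in degree $0$, this composite is determined by its effect on $H^0$, which is $\mathrm{Nm}(a)$. Thus the operator of $\mathcal M_1$ is the one induced by $\mathrm{Nm}(a)$.

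**The second system.** Let $\mathcal M_2=\mathrm H^n\mathsf C_H(\mathcal L)$, over the space
$$\mathrm H^n\mathsf C_H\big(\tau^{\ge n}(\delta^{h\Sigma})\big)=M_H\otimes H^n(\Sigma,\Lambda)=M_H.$$
We must check that $\mathrm{sp}$ is bijective.

By Proposition 4.5(3), every perverse cohomology sheaf of $\mathcal L$ is a direct summand of $\mathcal S_I(\psi^*W)$. By Theorem 2.1 for $H$ and induction on $b$, specialization is a quasi-isomorphism for $\mathsf C_H(\tau^{\le b}\mathcal L)$ for all $b$.

The complex $\tau^{>b}\mathcal L$ lies in ordinary degrees $>b-e$, where $e$ bounds the dimension of its support. So for large $b$ we have $\mathcal M_2=\mathrm H^n\mathsf C_H(\tau^{\le b}\mathcal L)$. Hence $\mathcal M_2$ is a system.

**The third system.** Let $\mathcal M_3=\mathrm H^0\mathsf C_H(\mathcal S_I(\psi^*W))$, over $M_H$, with the maps given by $x$ and $\xi$. Its operator is $\psi^*(a)$.

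**A morphism $\mathcal M_1\to\mathcal M_2$.** The map of Lemma 3.2 is proper and $\Sigma$-invariant. It commutes with the maps $\epsilon$ and with the partial Frobenius maps. Pullback along it, followed by projection to the summand $\mathcal K$, gives an equivariant map $\mathsf C_G(A)\to\mathsf C_H(\mathcal K)$. Take $\mathrm H^n$ of
$$\mathsf C_G(A)^{h\Sigma}\to\mathsf C_H(\mathcal K)^{h\Sigma}=\mathsf C_H(\mathcal K^{h\Sigma})\to\mathsf C_H(\mathcal L).$$
This construction is natural in $A$, commutes with base change to $s$, and respects partial Frobenius isomorphisms. It is therefore a morphism of systems. On the base spaces it is restriction of functions, $\widehat H^0(\Sigma,M_G)\to M_H$.

**A morphism $\mathcal M_3\to\mathcal M_2$.** Apply $\mathrm H^0\mathsf C_H$ to
$$\mathcal S_I(\psi^*W)\xrightarrow{\ \beta\ }\Phi(A)\longrightarrow{}^p\mathrm H^n(\mathcal K^{h\Sigma})\longrightarrow\mathcal L[n].$$
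The middle map is projection to the part on $\mathrm{Hk}^+$. The last map is the inclusion of the lowest perverse cohomology sheaf. All three maps respect Frobenius structures.

It remains to check that $\beta_s$ identifies $x$ and $\xi$ with $\Phi(x^{\otimes\ell})$ and $\Phi(\xi^{\otimes\ell})$, where $\Phi(\delta)=\delta$ by means of $\theta^{n/2}$. This can be checked after applying $\omega$. There it says that (4) sends $x$ to $x^{\otimes\ell}$, and that $\xi^{\otimes\ell}(w^{\otimes\ell})=\xi(w)^\ell=\xi(w)$. So we have a morphism of systems which is the identity on $M_H$.

**Conclusion.** The second morphism shows that the operator of $\mathcal M_2$ is $\psi^*(a)$. The first then shows that restriction $\widehat H^0(\Sigma,M_G)\to M_H$ intertwines $\mathrm{Nm}(a)$ with $\psi^*(a)$. Evaluating on the class of $f$ gives (1).

### 5.2. The remaining assertions

The assertion about tori is Proposition 4.5(1).

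For almost all $v$, the groups $K_v=\mathcal G(\mathcal O_v)$ and $K_{H,v}=\mathcal H(\mathcal O_v)$ are hyperspecial and $\psi$ is unramified. Moreover $(G(F_v)/K_v)^\Sigma=H(F_v)/K_{H,v}$, by Lemma 3.1 and Lang's theorem.

For $V$ unramified at $v$, let $h_V$ be the $\Lambda$-valued spherical Hecke function whose Satake transform is the character of $V$. The assertion that $\psi$ induces the normalized Brauer homomorphism means that
$$h_{\psi^*V}=h|_{H(F_v)},\qquad\text{where }h=h_V*\sigma h_V*\cdots*\sigma^{\ell-1}h_V.\tag{5}$$

Here, and only here, we use Lafforgue's "$S=T$" theorem ([La, §6], [F1, Appendix B]). It says that $e(\{1,2\},\mathrm{tr}_V(g_1g_2^{-1}),(\mathrm{Frob}_v,1))$ acts on $\mathcal A_G^{K_v}$ as $h_V$. So (1) gives
$$(hf)|_{\mathcal X_H}=h_{\psi^*V}(f|_{\mathcal X_H})\qquad\text{for }f\in(\mathcal A_G^{K_v})^\Sigma.$$

For $y\in\mathcal X_H$, the free $\Sigma$-orbits contribute zero to $(hf)(y)=\sum_{g\in G(F_v)/K_v}h(g)f(yg)$. Together with Lemma 3.3, this shows that the two sides of (5) act identically on $\mathcal A_H^{K_{H,v}}$.

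The group $H(F_v)$ acts freely on $\mathcal X_H$, and functions in $\mathcal A_H^{K_{H,v}}$ separate finite subsets of $\mathcal X_H/K_{H,v}$. So the Hecke action is faithful, and (5) follows. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** Let $\rho$ be automorphic of level $K_H=K\cap H(\mathbf A)$. By the definition of support, there is $f'\in\mathcal A_H^{K_H}$ with $\mathrm{Ann}(f')\subset\ker\chi_\rho$. By Lemma 3.3, $f'$ is the restriction of some $f\in(\mathcal A_G^K)^\Sigma$.

Suppose $a\in\mathrm{Exc}(G)$ kills $f$. Then so does its multiple $\mathrm{Nm}(a)$. By (1), $\psi^*(a)$ kills $f'$. Hence $\chi_{\psi\circ\rho}(a)=\chi_\rho(\psi^*a)=0$. Thus $\mathrm{Ann}(f)\subset\ker\chi_{\psi\circ\rho}$, and $\psi\circ\rho$ is automorphic of level $K$.

As $K$ ranges over neat $\Sigma$-stable subgroups, the groups $K_H$ form a basis of neighbourhoods of $1$ in $H(\mathbf A)$. So every automorphic $\rho$ is covered.

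Now let a finite $\ell$-group $P\neq1$ act on $G$. Choose a central subgroup $\Sigma$ of order $\ell$. Then $P/\Sigma$ acts on $G_1=(G^\Sigma)^\circ$, and $(G_1^{P/\Sigma})^\circ=(G^P)^\circ$. If $K$ is neat and $P$-stable, then $K\cap G_1(\mathbf A)$ is neat and $P/\Sigma$-stable. Induction on $|P|$ finishes the proof. ∎

**Proof of Theorem C.** Subgroups of $\ell$-groups are subnormal, so $E/F$ is a tower of cyclic extensions $E_2/E_1$ of degree $\ell$. Base change homomorphisms are transitive. It therefore suffices to treat
$$H=\mathrm{Res}_{E_1/F}H_{0,E_1},\qquad G=\mathrm{Res}_{E_2/F}H_{0,E_2},\qquad\Sigma=\mathrm{Gal}(E_2/E_1).$$
Over $F^s$ we have $G\cong H^\ell$, with $\Sigma$ permuting the factors cyclically. The standard homomorphism is $(h,\gamma)\mapsto(\Delta(h),\gamma)$, where $\Delta:\widehat H\to\widehat G\cong\widehat H^\ell$ is the diagonal. By Theorem B, it is enough to show that $\psi$ is $\widehat G(k)$-conjugate to it.

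*Step 1: $\psi(1,\gamma)=(1,\gamma)$.* The isomorphism $\alpha$ was defined using the pair $(B,T)$. Let $h\in H(F^s)$. Translation by $h$ on the Grassmannians commutes with $\Sigma$ and with $\iota$. It carries the weight decompositions for $(B,T)$ to those for the conjugate pair. It acts trivially on the total cohomology of equivariant sheaves, because $H$ is connected. Hence $\alpha$ depends only on the $H(F^s)$-conjugacy class of $(B,T)$.

In the present case, the $\Sigma$-stable Borel pairs of $G$ are the $\ell$th powers of Borel pairs of $H$. They form a single $H(F^s)$-conjugacy class. By transport of structure, $\alpha$ is therefore $\Gamma$-equivariant. So is (4). This proves Step 1.

*Step 2: the restriction to $\widehat H$.* By Proposition 4.5(1), each of the $\ell$ components of $\psi|_{\widehat H}$ is an endomorphism of $\widehat H$ which is the identity on $\widehat T_H$. The reduced identity component of its kernel is reductive of rank zero, so it is an isogeny.

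Isogenies agreeing on a maximal torus differ by conjugation by an element of that torus; this is the uniqueness part of the isogeny theorem [St2]. Hence $\psi|_{\widehat H}=\mathrm{Ad}(t)\circ\Delta$ for some $t\in\widehat T(k)$.

*Step 3: $t$ can be taken $\Gamma$-invariant.* Both $\psi|_{\widehat H}$ and $\Delta$ are $\Gamma$-equivariant. The centralizer of $\Delta(\widehat H)$ in $\widehat G(k)$ is the centre. So the image $\bar t$ of $t$ in $\widehat T_{\rm ad}(k)$ is $\Gamma$-invariant.

The group $\Gamma$ acts on $\widehat T$ through a finite group, say of order $b$, and it permutes the simple roots. These form a basis of $X^*(\widehat T_{\rm ad})$, so $\widehat T_{\rm ad}^\Gamma$ is a torus. Write $\bar t=\bar t_1^{\,b}$ with $\bar t_1\in\widehat T_{\rm ad}^\Gamma(k)$. The norm of any lift of $\bar t_1$ to $\widehat T(k)$ is a $\Gamma$-invariant lift of $\bar t$. Replace $t$ by this lift.

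Then $\psi(h,\gamma)=t\,(\Delta(h),\gamma)\,t^{-1}$, as required. ∎

## Appendix. Proof of Theorem 2.1

The argument is that of Lafforgue [La, §§7–8] and Xue [X1, X2], with the form of the Eichler–Shimura relation due to Xiao and Zhu [XZ]. No novelty is claimed.

Let $L=\widehat G\rtimes\Gamma_0$ be a finite form of ${}^LG$, unramified over $U$, such that $W$ is a representation of $L^I$. We work over $\overline{\mathbf F}_q$ and put $\mathcal F=\mathcal F_I(W)=\mathrm H^j\mathsf C_G(\mathcal S_I(W))$.

We use only the following formal properties, which follow from geometric Satake and base change [La, §§3–4]. The sheaves $\mathcal F_I(W)$ are functorial in $W$. They are compatible with fusion of legs. They carry commuting isomorphisms $F_i:\mathrm{Frob}_i^*\mathcal F\cong\mathcal F$ over all of $U^I$. When legs fuse, the product of their $F_i$ becomes the partial Frobenius of the fused leg.

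**Step 1: the Eichler–Shimura relation.** Let $v\in U(\mathbf F_{q^d})$. Add two legs $0,0'$ placed at $v$. Let them carry $\mathcal O(L)$, with action $\phi(g)\mapsto\phi(h_{0'}^{-1}gh_0)$; each computation takes place in a finite-dimensional subrepresentation.

For a class function $\phi$ on $L$, define an endomorphism $S_{\phi,v}$ of $\mathcal F$ in three steps: insert $\phi$, apply $F_0^d$, and evaluate at $1\in L$. Operations on disjoint sets of legs commute. So these endomorphisms commute with each other and with the $F_i$.

Fix $i\in I$ and put $\mathfrak B=\mathrm{End}_{L^{I\smallsetminus\{i\}}}(W)$. On the locus $x_i=v$, the same recipe defines $S_{\phi,v}$ for every conjugation-equivariant regular map $\phi:L\to\mathfrak B$, viewed as a map $W\to\mathcal O(L)\otimes W$. The assignment $\phi\mapsto S_{\phi,v}$ is an algebra homomorphism. To see multiplicativity, fuse the two pairs of added legs and use naturality for the multiplication of $\mathcal O(L)$.

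Let $\phi_0(g)$ be the action of $g$ on $W$ through the $i$th factor. The corresponding map factors as
$$W\to W\otimes\mathfrak B\to\mathcal O(L)\otimes W,\qquad w\mapsto w\otimes1,\qquad w\otimes b\mapsto(g\mapsto bgw).$$
In the middle term, let leg $0$ act on $W$, and let legs $i$ and $0'$ act on $\mathfrak B$ on the left and right. The second map is then equivariant for all legs separately. The insertion of $1$ does not involve leg $0$. So $F_0^d$ commutes with both maps. Since $\phi_0(1)=1$, we get $S_{\phi_0,v}=F_i^d$.

Apply Cayley–Hamilton to $\phi_0$ and its inverse. On the locus $x_i=v$, the operators $F_i^{\pm d}$ are then integral over an algebra generated by finitely many $S_{\phi,v}$, with $\phi$ class functions.

**Step 2: finiteness.** For a constructible subsheaf $\mathcal C\subset\mathcal F$ and $n\in\mathbf Z^I$, let $\mathcal C_n\subset\mathcal F$ be the image of $(\mathrm{Frob}^n)^*\mathcal C$ under $\prod F_i^{n_i}$. Negative exponents make sense because the partial Frobenius maps are universal homeomorphisms.

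Let $y\in U^I(\mathbf F_{q^d})$. By Step 1, there is a finitely generated commutative algebra $R$ acting on $\mathcal F$ and commuting with the $F_i$, such that
$$\sum_{n\in(d\mathbf Z)^I}R\cdot(\mathcal C_n)_y\quad\text{is a finite }R\text{-module}.\tag{6}$$

Also, the points $\mathrm{Frob}^n(s)$ for $n\in(d\mathbf Z)^I$ are Zariski dense in $U^I$. Indeed, they form a product of infinite subsets of $U(\overline F)$.

**Step 3: the Weil action, and surjectivity.** Given $\mathcal C$, choose $y$ at which it is lisse. For $n\in(d\mathbf Z)^I$, the sheaf $\mathcal C_n$ is also lisse at $y$. So (6) remains true with the stalks at $\zeta$ in place of those at $y$. Taking finitely many $\mathrm{FWeil}$-translates, we see that
$$M=\sum_{n\in\mathbf Z^I}R\cdot(\mathcal C_n)_\zeta$$
is a finite $R$-module stable under $\mathrm{FWeil}$. As $\mathcal C$ varies, these modules exhaust $\mathcal F_\zeta$.

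Drinfeld's lemma, in the form [X1, Lemma 7.4.2], says that a continuous $R$-linear action of $\mathrm{FWeil}$ on a finite module over a finitely generated commutative $\Lambda$-algebra $R$ factors through $\mathrm{Weil}_F^I$. This gives the second assertion of the theorem.

Choose a constructible $\mathcal C'\subset\mathcal F$ such that $\mathcal C'_\zeta$ generates $M$. By density, some $\mathcal C'_n$ is lisse at $s$. Its stalk at $\zeta$ also generates $M$, and lies in the image of the $R$-linear map $\mathrm{sp}$. So $\mathrm{sp}$ is surjective.

**Step 4: injectivity.** Suppose $\mathrm{sp}$ kills a nonzero germ. That germ generates a constructible $\mathcal C\subset\mathcal F$ with $\mathcal C_s\ne0$, supported in a proper closed subset $Z\subset U^I$. Choose $y$ on the diagonal $\Delta$ at which $\mathcal C|_\Delta$ is lisse.

By (6), finitely many of the $(\mathcal C_n)_y$ generate all of them over $R$, for $n\in(d\mathbf Z)^I$. So all germs in these stalks vanish outside a single proper closed subset $Z'$, a finite union of sets $(\mathrm{Frob}^n)^{-1}Z$.

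But a nonzero germ in $(\mathcal C_n)_y$ is nonzero at the generic point of $(\mathrm{Frob}^n)^{-1}\Delta$. Hence $Z'$ contains all these curves, contradicting density. ∎
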